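\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Misiurewicz polynomials and dynamical units in every period}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $d$ be a prime power. Benedetto and Goksel conjectured that if $\ell\mid n$, then the Misiurewicz polynomial of type $(m,\ell)$ for $z^d+c$ never takes a unit value at a root of the one of type $(m,n)$. They proved this for $d=2$ and certain $\ell$, under an irreducibility hypothesis. We prove the conjecture unconditionally for every prime power $d$, every $m\geq 4$, and all $n$ and $\ell$. For $m=2,3$ we prove it unconditionally in many degrees, and under irreducibility in all degrees. The main step is a proof, with no exceptional cases, of their conjecture that the resultant of a multiplier polynomial and a cyclotomic polynomial is never a unit.
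\end{abstract}

\maketitle

\section{Introduction}
Fix an integer $d\geq 2$. Let $f(z):=z^d+c$, write $f^i$ for its $i$-th iterate, and set $a_i:=f^i(0)\in\ZZ[c]$. For $m\geq 2$ and $n\geq 1$, a parameter $c_0$ is \emph{Misiurewicz of type $(m,n)$} if $a_m(c_0)$ is the first periodic point in the orbit of $0$ and has exact period $n$. Then $a_{m+n-1}(c_0)=\zeta a_{m-1}(c_0)$ for a $d$-th root of unity $\zeta\neq 1$. The parameters with given $m,n,\zeta$ are the roots of the \emph{Misiurewicz polynomial}
\[ G_{d,m,n}^{\zeta}:=\prod_{k|n}\bigg(\frac{a_{m+k-1}-\zeta a_{m-1}}{a_k^{\kappa}}\bigg)^{\mu(n/k)},
\quad\text{where}\quad
\kappa:=\begin{cases}1&\text{if } n\mid m-1,\\ 0&\text{otherwise.}\end{cases} \]
It is monic, lies in $\ZZ[\zeta][c]$, and has simple roots \cite[Theorem~2.1]{BG1}.

Misiurewicz parameters are dynamical analogues of singular moduli, whose differences are never algebraic units by a theorem of Li \cite{Li}. For $d$ a prime power and $c_0$ a root of $G_{d,m,n}^{\zeta}$, Benedetto and Goksel \cite{BG1} determined when $G_{d,j,\ell}^{\zeta}(c_0)$ is a unit, provided $j\neq m$. For $j=m$ they proposed the following.

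\begin{conj}[{\cite[Conjecture~1.3]{BG2}}]
\label{conj:main}
Let $d$ be a prime power, let $c_0$ be a root of $G_{d,m,n}^{\zeta}$, and let $1\leq\ell\leq n$. Then $G_{d,m,\ell}^{\zeta}(c_0)$ is an algebraic unit if and only if $\ell\nmid n$.
\end{conj}

They proved the \emph{if} direction for all $d$ in \cite[Proposition~2.1]{BG2}. Their main result, \cite[Theorem~1.7]{BG2}, gives the \emph{only if} direction for $d=2$ and $\ell=1,2$, assuming that $G_{2,m,n}^{-1}$ is irreducible. In \cite[Theorem~1.3]{BG3} they treated $d=2$ and primes $\ell<1024$, assuming that both $G_{2,m,n}^{-1}$ and $G_{2,m,\ell}^{-1}$ are irreducible. Our main result removes the restrictions on $d$ and $\ell$, and for $m\geq 4$ it also removes the irreducibility hypothesis.

\begin{thm}
\label{thm:main}
Let $d,m\geq 2$, and let $\zeta\neq 1$ be a $d$-th root of unity.
\begin{enumerate}
\item Suppose that $d=p^e$ is a prime power, that $\zeta$ has order $p^r$, and that
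\begin{equation}
\label{eq:range}
m\geq 4,\qquad\text{or}\quad m=3\text{ and }d\neq 2,4,\qquad\text{or}\quad m=2\text{ and }p^r\geq 5e.
\end{equation}
Then Conjecture~\ref{conj:main} holds for all $n$ and $\ell$.
\item For arbitrary $d$ and $m$, and for every $\ell\mid n$, there is a root $c_0$ of $G_{d,m,n}^{\zeta}$ such that $G_{d,m,\ell}^{\zeta}(c_0)$ is not a unit. The conclusion of Conjecture~\ref{conj:main} holds whenever $G_{d,m,n}^{\zeta}$ is irreducible over $\QQ(\zeta)$.
\end{enumerate}
\end{thm}

In particular, the conjecture holds without restriction when $d\geq 5$ is prime. We do not obtain it in full: outside the range~\eqref{eq:range}, for instance when $d=2$ and $m=2,3$, our result for all roots still depends on irreducibility.

For a Misiurewicz parameter $c_0$, let $\lambda(c_0)$ be the multiplier of the cycle in its critical orbit. The \emph{multiplier polynomial} of \cite{BG2} is
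\[ P_{d,m,n}^{\zeta}(x):=\prod_{G_{d,m,n}^{\zeta}(c_0)=0}\big(x-\lambda(c_0)\big)\in\ZZ[\zeta][x]. \]
Write $\Phi_k$ for the $k$-th cyclotomic polynomial. The heart of this paper is the next theorem, which proves Conjectures~1.4, 5.2 and~9.1 of \cite{BG2}.

\begin{thm}
\label{thm:res}
Let $d,m\geq 2$ and $n,k\geq 1$, and let $\zeta\neq 1$ be a $d$-th root of unity. Then $\Res(P_{d,m,n}^{\zeta},\Phi_k)$ is not a unit in $\ZZ[\zeta]$. Moreover,
\[ \log\big|N_{\QQ(\zeta)/\QQ}\Res(P_{d,m,n}^{\zeta},\Phi_k)\big|\asymp n\deg(P_{d,m,n}^{\zeta})\deg(\Phi_k), \]
with positive implied constants depending only on $d$.
\end{thm}

The approach to these resultants in \cite{BG2,BG3} is $2$-adic. Ours is archimedean, except in a few small periods, where we use the $p$-special polynomials of \cite{BG2}. It rests on an explicit form of the classical fact that the cycle in a strictly preperiodic critical orbit is repelling.

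To pass from one root to all roots we need irreducibility. It was proved for $d=2$ and $n\leq 3$ in \cite{BEK,Gok19,Gok20}, and for $d$ a prime power and $n=1$ in \cite[Corollary~1.5]{BG1}. We prove the further cases that we need.

\begin{thm}
\label{thm:irr}
Under the hypotheses of Theorem~\ref{thm:main}\textup{(1)}, the polynomial $G_{d,m,n}^{\zeta}$ is irreducible over $\QQ(\zeta)$ for every $n\geq 1$.
\end{thm}

The proof feeds the ramification at $p$ found in \cite{BEK,Gok19,BG1} into an interpolation determinant on a dynatomic curve, in the style of Bombieri and Pila \cite{BP} and Heath-Brown \cite{HB}. The freedom to change the lower-order terms of its columns is familiar from Zaharjuta's work on the transfinite diameter \cite{Zah}.

The paper is organized as follows. Section~\ref{sec:curve} collects facts about dynatomic curves and bounds the multiplier polynomials from above. Section~\ref{sec:mult} bounds the multipliers from below. We prove Theorem~\ref{thm:res} in Sections~\ref{sec:large} and~\ref{sec:small}, Theorem~\ref{thm:irr} in Section~\ref{sec:irr}, and Theorem~\ref{thm:main} in Section~\ref{sec:finish}.

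\section{Dynatomic curves}
\label{sec:curve}
Write $G:=G_{d,m,n}^{\zeta}$ and $P:=P_{d,m,n}^{\zeta}$, and set
\[ M:=d^{m-1},\qquad \nu:=\sum_{k|n}\mu(n/k)d^k,\qquad g:=[\QQ(\zeta):\QQ],\qquad B:=2^{1/(d-1)}. \]
Then $G$ and $P$ have degree $N:=(M-\kappa)\nu/d$. Recall that if the orbit of $0$ is bounded, then every point with bounded orbit has absolute value at most $B$. The orbit of $0$ is bounded whenever $f$ has a non-repelling cycle in $\CC$; see \cite{Mil}.

When $d=p^e$, we will use \cite[Theorem~1.4]{BG1}, which says that for every root $c_0$ of $G$ and every positive multiple $i$ of $n$,
\begin{equation}
\label{eq:ram}
\langle a_i(c_0)\rangle^{g(M-\kappa)}=\langle p\rangle \quad\text{as ideals of the ring of integers of }\QQ(c_0).
\end{equation}

Let $Y$ be the curve $f^n(z)=z$ in the $(c,z)$-plane. The functions $z_i:=f^i(z)$, for $i\in\ZZ/n\ZZ$, identify $Y$ with the curve in $\mathbb{A}^n$ given by
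\begin{equation}
\label{eq:Y}
z_{i+1}-z_i^d=z_1-z_0^d\qquad(1\leq i\leq n-1),
\end{equation}
and then $c=z_1-z_0^d$. At infinity the homogenized equations become $z_i^d=z_0^d$, which define $d^{n-1}$ reduced points. Hence the closure $\overline{Y}\subseteq\PP^n$ is a reduced complete intersection that meets the hyperplane at infinity transversally.

The \emph{dynatomic curve} $Y^*\subseteq Y$ is the zero set of $\Psi(c,z):=\prod_{k|n}(f^k(z)-z)^{\mu(n/k)}$. It is smooth and irreducible over $\CC$; see \cite[Theorems~1.1 and~1.2]{GO}, which build on work of Douady--Hubbard, Bousch, Lau--Schleicher and Buff--Tan. Since $\deg_c\Psi=\nu/d$, it has degree $\nu/d$ in $\mathbb{A}^n$ and has $\nu/d$ punctures. At each puncture, $1/z_0$ is a local parameter, $|z_i/z_0|\to 1$, and $c/z_0^d\to -1$. We consider two functions on $Y^*$:
\[ \lambda:=d^n(z_0\cdots z_{n-1})^{d-1}\qquad\text{and}\qquad h:=z_0-\zeta a_{m-1}(c). \]
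We have $\Psi(c,\zeta a_{m-1})=G\cdot\prod_{k|n}a_k^{\kappa\mu(n/k)}$, and this polynomial has $M\nu/d$ distinct roots \cite[Section~2]{BG1}. As $h$ has a pole of order $M$ at each puncture, its zeros are simple. One zero lies over each root $c_0$ of $G$, and there $\lambda=\lambda(c_0)$. At the other $\kappa\nu/d$ zeros we have $z_0=0$.

\begin{lemma}
\label{lem:upper}
For all $|x|\leq 1$, we have
\[ \frac{1}{N}\log|P(x)|\leq n\log d+\sigma,\qquad\text{where}\quad \sigma:=\frac{n(d\log 2+\kappa\log d)}{M-\kappa}. \]
\end{lemma}

\begin{proof}
The map $\lambda:Y^*\to\CC$ is finite of degree $n(d-1)\nu/d$. The norm $F(x):=\prod_{\lambda(Q)=x}h(Q)$ is therefore a polynomial, equal to $Cx^{\kappa\nu/d}P(x)$ for some constant $C$. As $x\to\infty$, we have $|F(x)|\sim|x/d^n|^{M\nu/d}$, so $|C|=d^{-nM\nu/d}$.

If $|x|=1$, then each $Q$ in the product gives a non-repelling cycle, and hence $|h(Q)|\leq 2B$. Since $(2B)^{d-1}=2^d$, we obtain
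\[ \log|P(x)|\leq \frac{\nu}{d}\big(nM\log d+nd\log 2\big). \]
Now divide by $N$ and apply the maximum principle.
\end{proof}

\section{A lower bound for multipliers}
\label{sec:mult}
From now on, set
\[ s:=\frac{m+n-2}{n}\geq 1,\qquad \eps:=\frac{1}{24d^2s^4}\leq\frac{1}{96},\qquad L:=\log\frac{1}{\eps}. \]

\begin{thm}
\label{thm:gap}
If $c_0$ is Misiurewicz of type $(m,n)$, then $|\lambda(c_0)|\geq 1+\eps$.
\end{thm}

\begin{proof}
Take $c=c_0$, and let $\Sigma:=\{a_1,\dots,a_{m+n-1}\}$, which does not contain $0$. The surface $\Omega:=\CC\smallsetminus\Sigma$ is hyperbolic, of area $2\pi(m+n-2)$. The set $\Omega':=f^{-1}(\Omega)$ is a proper subset of $\Omega$, and $f:\Omega'\to\Omega$ is a covering. For each point $z$ of the cycle, choose a universal covering $\Pi_z:\HH\to\Omega$ for which the cusp $\infty$ lies over $z$ and has stabilizer generated by $\tau\mapsto\tau+1$.

\smallskip
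\textbf{Step 1}. Let $x\in\RR$ be a cusp of $\Pi_z$ lying over a point of $\Sigma$. There is a unique $\delta(x)>0$ such that, in the coordinate $\xi_x:=\delta(x)/(x-\tau)$, the stabilizer of $x$ is generated by $\xi_x\mapsto\xi_x+1$. We also set $\xi_\infty:=\tau$. The horoball $\im\xi_x>1/t$ has area $t$ modulo the stabilizer, and it has Euclidean diameter $t\delta(x)$. The horoballs with $t=1$ are disjoint, by Shimizu's lemma. Hence $\delta(x)$ attains a maximum $\delta$ over all such pairs $(z,x)$.

For $t=\delta^{-1/2}$, these horoballs have diameter at most $1/t$, so they miss $\{\im\tau>1/t\}$. Thus the cusp neighborhoods of area $t$ at the $n$ points of the cycle are embedded in $\Omega$ and pairwise disjoint. Comparing areas gives
\begin{equation}
\label{eq:delta}
\delta\geq(2\pi s)^{-2}.
\end{equation}

\textbf{Step 2}. For $z$ in the cycle, lift $\Pi_{f(z)}$ through $f$, using the branch near $z$, and then through $\Pi_z$. This gives a holomorphic map $T_z:\HH\to\HH$ with
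\[ f\circ\Pi_z\circ T_z=\Pi_{f(z)}\qquad\text{and}\qquad T_z(\tau+1)=T_z(\tau)+1. \]
In the coordinate $q=e^{2\pi i\tau}$, it induces a map $\widehat T_z:\DD\to\DD$ whose only zero is a simple zero at $0$. The chain rule gives $\prod_z\widehat T_z'(0)=1/\lambda(c_0)$. Each $T_z$ omits $\Pi_z^{-1}(\Omega\smallsetminus\Omega')$, so by the Schwarz lemma, $|\widehat T_z'(0)|<1$ and $\im T_z(\tau)>\im\tau$. It therefore suffices to find one $z$ with $1/|\widehat T_z'(0)|\geq 1+\eps$.

Choose $z$ and a cusp $x$ of $\Pi_{f(z)}$, over some $b\in\Sigma$, with $\delta(x)=\delta$. Write $T:=T_z$. As $\im\xi_x\to\infty$, the point $\Pi_z(T(\tau))$ tends to some $b'\in f^{-1}(b)$. We consider two cases.

\smallskip
\textbf{Case 1}. Suppose that $b'\in\Sigma$. Then $b'\neq 0$, so $f$ is injective near $b'$. Hence there is a cusp $x'$ of $\Pi_z$ over $b'$ such that $T$, written in the coordinates $\xi_x$ and $\xi_{x'}$, commutes with translation by $1$. By the Schwarz lemma,
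\[ \im\xi_{x'}\big(T(x+iy)\big)\geq\im\xi_x(x+iy)=\delta/y\qquad\text{for all } y>0. \]
If $x'\in\RR$, then the left side is at most $\delta(x')/\im T(x+iy)<\delta(x')/y$, which contradicts the maximality of $\delta$. So $x'=\infty$, and $\im T(x+iy)\geq\delta/y$.

The function $\log|q/\widehat T(q)|=2\pi(\im T(\tau)-\im\tau)$ is positive and harmonic on $\DD$. Harnack's inequality gives
\[ 2\pi(\delta/y-y)\leq\coth(\pi y)\log\big(1/|\widehat T'(0)|\big). \]
Letting $y\to 0$, we get $\log(1/|\widehat T'(0)|)\geq 2\pi^2\delta\geq 1/(2s^2)>\eps$.

\smallskip
\textbf{Case 2}. Suppose that $b'\notin\Sigma$. Then $T(\tau)$ tends to a point $w\in\Pi_z^{-1}(b')$, and $T$ is invariant under $\xi_x\mapsto\xi_x+d$, because the local degree of $f$ at $b'$ divides $d$. The Schwarz lemma in the coordinate $e^{2\pi i\xi_x/d}$ yields
\[ \bigg|\frac{T(x+iy)-w}{T(x+iy)-\overline{w}}\bigg|\leq e^{-2\pi\delta/(dy)}. \]
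As $y\to\infty$, we have $T(x+iy)=iy+O(1)$, so the left side is $1-2\im w/y+o(1/y)$. Hence $\im w\geq\pi\delta/d$, and~\eqref{eq:delta} shows that $t:=2\pi\im w\geq 1/(2ds^2)$.

The map $\widehat T$ omits the point $q_0:=e^{2\pi iw}$, which has modulus $e^{-t}$. At $0$, the hyperbolic density of $\DD\smallsetminus\{q_0\}$ is $(\sinh t)/t$ times that of $\DD$. By the Schwarz--Pick lemma,
\[ \frac{1}{|\widehat T'(0)|}\geq\frac{\sinh t}{t}\geq 1+\frac{t^2}{6}\geq 1+\eps. \qedhere \]
\end{proof}

\section{Multiplier polynomials: large periods}
\label{sec:large}
Let $\calR_k$ be the mean of $\log|\lambda-\eta|$, where $\eta$ runs over the primitive $k$-th roots of unity, and $\lambda$ runs over the $gN$ roots of the polynomials $P_{d,m,n}^{\zeta'}$ with $\zeta'$ conjugate to $\zeta$. Then
\[ \log\big|N_{\QQ(\zeta)/\QQ}\Res(P,\Phi_k)\big|=gN\deg(\Phi_k)\,\calR_k, \]
so the resultant is a non-unit exactly when $\calR_k>0$. Each $\lambda/d^n$ is a nonzero algebraic integer, and the points of the cycle are bounded by $B$. Hence
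\begin{equation}
\label{eq:mean}
\text{the mean of }\log|\lambda|\text{ is at least }n\log d,\quad\text{and}\quad 1+\eps\leq|\lambda|\leq(2d)^n.
\end{equation}
We give two lower bounds for $\calR_k$. The first is useful for short tails and the second for long ones.

\begin{lemma}
\label{lem:short}
Suppose that $nd^2\geq 16$ and that
\begin{equation}
\label{eq:short}
(\log d-0.003)\log\big((2d)^n-1\big)>L\log 2.
\end{equation}
Then $\calR_k>0$ for all $k$.
\end{lemma}

\begin{proof}
We have $\log|\lambda-\eta|\geq\log(e^y-1)$, where $y:=\log|\lambda|$ lies between $y_0:=\log(1+\eps)$ and $y_1:=n\log(2d)$. The function $\log(e^y-1)$ is increasing and concave, so it lies above its chord on $[y_0,y_1]$. By~\eqref{eq:mean},
\[ (y_1-y_0)\calR_k\geq(n\log d-y_0)\log\big((2d)^n-1\big)-nL\log 2. \]
Finally, $y_0/n\leq 1/(24nd^2)<0.003$.
\end{proof}

\begin{lemma}
\label{lem:long}
If $\sigma\leq 1/16$, then $\calR_k\geq n\log d-(2L+1)\sqrt{\sigma}$ for all $k$.
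\end{lemma}

\begin{proof}
Set $\rho:=\sqrt\sigma\leq 1/4$, $t:=(1-\rho)/(1+\rho)$, and $H(w):=\re\frac{1+tw}{1-tw}$.

\smallskip
\textbf{Step 1}. We claim that for $|w|\leq 1/(1+\eps)$,
\begin{equation}
\label{eq:kernel}
\log|1-w|\geq\log|1-tw|-L\rho H(w).
\end{equation}
The identity
\[ 1-\rho\,\frac{1+tw}{1-tw}=(1-\rho)\frac{1-w}{1-tw} \]
shows that $|1-w|/|1-tw|\geq 1-\rho H(w)$. Since $0<H(w)\leq H(|w|)$ and $1-t\leq 2/5$, it also shows that
\[ 1-\rho H(w)\geq\frac{(1-\rho)\eps}{1+\eps-t}\geq 1.8\eps. \]
The inequality $\log(1-y)\geq -Ly$ holds at $y=0$. It holds at $y=1-1.8\eps$ because $1.8\eps L<\log 1.8$. By concavity it holds in between, and~\eqref{eq:kernel} follows.

\smallskip
\textbf{Step 2}. Let $\omega:=\frac1N\log|P(0)|-n\log d$ and $u(x):=\frac1N\log|P(x)/P(0)|$. By Lemma~\ref{lem:upper} and Theorem~\ref{thm:gap}, the function $V:=\sigma-\omega-u$ is nonnegative and harmonic on $\DD$, with $V(0)=\sigma-\omega$. Its Poisson representation gives
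\[ -u(t\eta)\leq V(t\eta)\leq\frac{V(0)}{\rho}\qquad\text{and}\qquad \frac{\partial}{\partial t}V(t\eta)\leq\frac{2V(0)}{(1-t)^2}. \]
The mean of $H(\eta/\lambda)$ over the roots $\lambda$ of $P$ equals $1+2t\frac{\partial}{\partial t}V(t\eta)$, so it is at most $1+V(0)/\rho^2$. Averaging~\eqref{eq:kernel} over $w=\eta/\lambda$, we find
\[ \frac1N\log|P(\eta)|=n\log d+\omega+u(\eta)\geq n\log d+\omega-L\rho-\frac{(L+1)(\sigma-\omega)}{\rho}. \]
The right side is an increasing affine function of $\omega$, and by~\eqref{eq:mean} the mean of $\omega$ over the conjugates of $\zeta$ is nonnegative. Averaging over those conjugates and over $\eta$ finishes the proof.
\end{proof}

\begin{prop}
\label{prop:large}
Suppose that $d=2$ and $n\geq 6$, or that $d\in\{3,4\}$ and $n\geq 3$, or that $d\geq 5$ and $n\geq 2$. Then $\calR_k>0$ for all $m\geq 2$ and $k\geq 1$.
\end{prop}

\begin{proof}
\textbf{Case 1}. Assume that $m\leq n+2$, so that $L\leq\log(384d^2)$. The left side of~\eqref{eq:short} increases with $n$, so it suffices to check~\eqref{eq:short} with this bound for $L$ and the least allowed $n$. For $(d,n)=(2,6),(3,3),(4,3)$, the left side exceeds $5.7$, $5.8$, $8.6$, and the right side is less than $5.1$, $5.7$, $6.1$, respectively. For $d\geq 5$ and $n=2$, put $y:=\log(4d^2-1)>4.5$. The left side is then at least $1.6y$, and the right side is at most $0.7(y+4.6)<1.6y$.

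\smallskip
\textbf{Case 2}. Assume that $m\geq n+3$. Then $M\geq 243$, and since $(\log_2d)/d<0.53$, we have $\sigma\leq 1.08\,nd^{2-m}<1/16$. By Lemma~\ref{lem:long}, it suffices to show that
\[ E(d,m,n):=\frac{1.04\,d^{1-m/2}(2L+1)}{\sqrt n\,\log d}<1. \]
This quantity decreases in $d$ and in $n$. It also decreases in $m$, because raising $m$ by $1$ adds at most $8/(m+n-2)\leq 8/5$ to $2L+1\geq 10$. We compute
\[ E(2,9,6)<0.89,\quad E(3,7,3)<0.69,\quad E(4,6,3)<0.54,\quad E(5,5,2)<0.87. \]
Only $(d,m,n)=(3,6,3)$ remains. There $\kappa=0$ and $\sigma=(\log 2)/27$, so that $(2L+1)\sqrt\sigma<2.98<3\log 3$.
\end{proof}

\section{Multiplier polynomials: small periods}
\label{sec:small}
Let $p$ be a prime, and let $v$ be the $p$-adic valuation with $v(p)=1$. Following \cite{BG2}, a monic polynomial $x^i+A_{i-1}x^{i-1}+\dots+A_0\in\ZZ[x]$ is \emph{$p$-special} if $v(A_j)>v(A_{i-1})>v(2)$ for all $j\leq i-2$. Powers of $p$-special polynomials are $p$-special \cite[Lemma~6.3]{BG2}. If $Q$ is $p$-special, then $|\Res(Q,\Phi_k)|>1$ for all $k$ \cite[Theorem~6.2]{BG2}. In that case, $\Phi_k$ takes a non-unit value at some root of $Q$.

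The polynomial $P_{2,m,n}^{-1}$ is $2$-special for all $m\geq2$ when $n=1,2$ by \cite[Theorem~7.2]{BG2}, and when $n=3,5$ by \cite[Section~4]{BG3}. In view of Proposition~\ref{prop:large}, we are left with $n=1$ and $d\geq 3$, and with the pairs $(d,n)=(2,4),(3,2),(4,2)$.

\begin{prop}
\label{prop:one}
If $d\geq 3$ and $n=1$, then $\calR_k>0$ for all $m\geq2$ and $k\geq1$.
\end{prop}

\begin{proof}
If $m=2$, then $c^{d-1}=\zeta-1$, so $|\lambda|=d|\zeta-1|\geq 4$ and we are done. Assume that $m\geq 3$. Since $d\geq 3$, there is a prime $p$ with $v(d)>v(2)$.

If $z$ is a fixed point of $f$ and $w:=z^{d-1}$, then $a_i=zb_i(w)$, where $b_1:=1-w$ and $b_{i+1}:=1-w+wb_i^d$. The degree of $b_i$ is $D_i:=1+d+\dots+d^{i-1}$. The monic polynomials $Q_i(x):=\pm d^{D_i}b_i(x/d)$ satisfy
\[ Q_1=x-d\qquad\text{and}\qquad Q_{i+1}=xQ_i^d\pm d^{D_{i+1}-1}(x-d). \]
Since $D_{i+1}-1>i+1$, induction shows that $Q_i$ is $p$-special, with second coefficient $-d^i$.

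Let $Q\in\ZZ[x]$ be the monic polynomial whose roots are the numbers $dw$ for which $b_{m-1}(w)$ is conjugate to $\zeta^{-1}$. Then $Q$ is congruent to $Q_{m-1}^g$ modulo $d^{D_{m-1}}$, and both have second coefficient $-gd^{m-1}$. As $D_{m-1}-(m-1)\geq d-1>v(g)$, the polynomial $Q$ is $p$-special. Each root of $Q$ is nonzero, and it is the multiplier at a root of some $G_{d,m,1}^{\zeta'}$, namely $c=z-z^d$ with $z^{d-1}=w$. Hence $\calR_k>0$.
\end{proof}

For the three remaining pairs we compute power sums. Fix $b\geq 1$, and let $\psi:=(z_0\cdots z_{n-1})^b$ and $w:=nb$. Let $S_j(m)\in\ZZ[\zeta]$ be the sum of $\psi^j$ over the zeros of $h$ on $Y^*$, or equivalently over the roots of $G$. Let $\Lambda_j\in\ZZ[c]$ be the trace of $\psi^j$ from $Y^*$ to the $c$-line. Then $\deg\Lambda_j\leq jw/d$, and $\Lambda_j\in n\ZZ[c]$ because $\psi$ is constant on cycles. The next lemma is a variant of the trace relation that Benedetto and Goksel prove for $d=2$ in \cite[Section~3]{BG3}.

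\begin{lemma}
\label{lem:sums}
If $jw+1<d^i$ and $i\leq m-1$, then
\[ S_j(m)=d^{m-1-i}S_j(i+1)=d^{m-1-i}\sum_{a_i(\gamma)=0}\Lambda_j(\gamma). \]
\end{lemma}

\begin{proof}
At each puncture, $h/a_{m-1}=-\zeta+O(z_0^{1-M})$. Since $jw+1<M$, the logarithmic differential of $h/a_{m-1}$, multiplied by $\psi^j$, has no pole there. The residue theorem gives $S_j(m)=\sum_{a_{m-1}(\gamma)=0}\Lambda_j(\gamma)$, and likewise for $S_j(i+1)$. Because $a_{t+1}=a_t^d+c$, each power sum of order less than $d^t-1$ of the roots of $a_{t+1}$ is $d$ times the corresponding power sum for $a_t$. Apply this for $i\leq t\leq m-2$.
\end{proof}

\begin{prop}
\label{prop:three}
If $(d,n)$ is $(2,4)$, $(3,2)$ or $(4,2)$, then $\calR_k>0$ for all $m\geq2$ and $k\geq1$.
\end{prop}

\begin{proof}
Lemma~\ref{lem:short} covers $(2,4)$ with $m\leq 3$, and $(3,2)$ and $(4,2)$ with $m=2$. In these cases the left side of~\eqref{eq:short} exceeds $3.82$, $3.89$, $5.7$, and the right side is less than $3.79$, $3.73$, $4.2$, respectively. We now consider the larger values of $m$.

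Let $p$ be the prime dividing $d$, and let $i_j$ be the least $i$ with $d^i>jw+1$. By~\eqref{eq:ram}, the values of $\psi$ lie in every prime above $p$. Lemma~\ref{lem:sums} therefore gives
\begin{equation}
\label{eq:Sj}
v(S_j(m))>(m-1-i_j)v(d),
\end{equation}
which is also clear if $i_j>m-1$.

In each case below we choose a multiple $\theta$ of $\psi$, and we write $s_j$ for the sum of $\theta^j$ over the roots of $G$. Let $Q\in\ZZ[x]$ be the monic polynomial whose roots are the values of $\theta$ for all conjugates of $\zeta$. Its power sums $t_j$ are the traces of the $s_j$ to $\QQ$. Expanding $\prod(1-\theta x)=\exp(-\sum_jt_jx^j/j)$ shows that $Q$ is $p$-special provided that
\begin{equation}
\label{eq:crit}
v(t_j/j)>v(t_1)>v(2)\qquad\text{for all } j\geq 2.
\end{equation}

\textbf{Case 1}. Let $(d,n)=(2,4)$ and $m\geq 4$. Take $b=1$ and $\theta=16\psi=\lambda$. The sum of $(f^4)'$ over the fixed points of $f^4$ is $240$, as one sees from the residue at infinity of $(f^4)'((f^4)'-1)/(f^4-z)$. Removing the points of periods $1$ and $2$ gives
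\[ \Lambda_1=15-(1-4c+2c^2)-2(c+1)^2=12-4c^2. \]
Summing over the roots of $a_3=c^4+2c^3+c^2+c$, we get $S_1(m)=40\cdot 2^{m-4}$, so $v(s_1)=m+3$. For $j\geq 3$ we have $i_j\leq 4j-4-v(j)$, and then~\eqref{eq:Sj} gives $v(s_j/j)>m+3$. If $m=4$, then $v(s_2/2)>7$ because $v(S_2)>0$. If $m\geq 5$, then Lemma~\ref{lem:sums} with $i=4$ and $\Lambda_2\in 4\ZZ[c]$ gives $v(s_2/2)\geq m+4$. Thus~\eqref{eq:crit} holds.

\smallskip
\textbf{Case 2}. Let $(d,n)=(3,2)$ and $m\geq 3$. Take $b=1$ and $\theta=3\psi$, so that $\theta^2=\lambda$. The polynomial $\Lambda_1$ is constant, and evaluating it at $c=0$ gives $\Lambda_1=-2$. Hence $s_1=-2\cdot 3^{m-1}$. For all $j\geq 2$ we have $i_j\leq j-v(j)$, so $v(s_j/j)>m-1$ by~\eqref{eq:Sj}. As $g=2$ is prime to $3$, condition~\eqref{eq:crit} holds. Thus some $\Phi_{2k}(\theta)$ is a non-unit, and it divides $\Phi_k(\lambda)$.

\smallskip
\textbf{Case 3}. Let $(d,n)=(4,2)$ and $m\geq 3$. Take $b=3$ and $\theta=16\psi=\lambda$. The symmetry $(c,z)\mapsto(\omega c,\omega z)$ with $\omega^3=1$ shows that $\Lambda_j\in\ZZ[c^3]$, and $\Lambda_j(0)=12$. Hence $\Lambda_1=12$ and $v(s_1)=2m+2$.

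At the three punctures, $z_1/z_0$ tends to $-1$ and $\pm\sqrt{-1}$. Each puncture has four branches over the $c$-line, on which $\psi^2\sim -c^3(z_1/z_0)^2$. So $\Lambda_2=12+4c^3$, and Lemma~\ref{lem:sums} with $i=2$ gives $v(s_2/2)\geq 2m+3$. For $j\geq 3$ we have $2i_j\leq 4j-5-v(j)$, and~\eqref{eq:Sj} gives $v(s_j/j)\geq 2m+3$ as well. If $\zeta=\pm\sqrt{-1}$, taking traces raises $v(s_1)$ and these lower bounds by $1$. Thus~\eqref{eq:crit} holds for every $\zeta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:res}]
We have now shown that $\calR_k>0$ in every case, which is the first assertion. For the second, we must show that $\calR_k\asymp n$. The upper bound follows from~\eqref{eq:mean}.

If $m\leq n+2$, then~\eqref{eq:mean} gives $\calR_k\geq n\log d-\log(1+384d^2)$. If $m\geq n+3$, then $(2L+1)\sqrt\sigma\to 0$ as $m\to\infty$, uniformly in $n$, and Lemma~\ref{lem:long} applies. So for fixed $d$, we have $\calR_k\geq\frac12n\log d$ for all $k$, apart from finitely many $(m,n,\zeta)$. For each of those, $\calR_k$ is positive for all $k$. It also tends to the mean of $\log|\lambda|$ as $k\to\infty$, since $|\lambda|>1$ and the primitive $k$-th roots of unity equidistribute. Hence $\inf_k\calR_k>0$.
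\end{proof}

\section{Irreducibility}
\label{sec:irr}
In this section, $d=p^e$, the order of $\zeta$ is $p^r$, and $n\geq 2$. With $\varphi$ denoting Euler's function, define
\[ X:=p^{r-e}(M-\kappa),\qquad W:=ng(M-\kappa)=nX\varphi(d), \]
\[ \beta:=\frac{(d-1)\log p}{\varphi(d)},\qquad \gamma:=\max\Big\{\beta,\frac{\beta}{2}+\log 2\Big\}. \]

\begin{prop}
\label{prop:det}
If $G$ is reducible over $\QQ(\zeta)$, then
\begin{equation}
\label{eq:det}
\frac{nX}{2}\log p\leq\log\frac W2+(n-1)(\log d+\gamma)+(\log_d2)\log\Big(\frac W2+n(d-1)\Big).
\end{equation}
\end{prop}

\begin{proof}
Consider the $gN$ roots of the polynomials $G_{d,m,n}^{\zeta'}$ with $\zeta'$ conjugate to $\zeta$. Each root $c_0$ determines its $\zeta'$, which lies in $\QQ(c_0)$. As $G$ is reducible, these roots form more than one Galois orbit over $\QQ$. Choose an orbit containing at most half of them. Let $A\subseteq Y^*$ be the set of pairs $(c,z)$ with $c$ in this orbit and $z$ in the cycle of its critical orbit. Then $A$ is Galois stable, its coordinates are algebraic integers, and
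\[ a:=|A|\leq\frac{W\nu}{2d}\leq\frac W2\,d^{n-1}. \]

\textbf{Step 1}. Let $k_1:=(n-1)(d-1)-2$, and let $k_0$ be the least integer greater than $k_1+W/2$. We claim that every function on $A$ is the restriction of a polynomial in $z_0,\dots,z_{n-1}$ of degree at most $k_0$.

Since $\overline Y$ is a complete intersection, its dualizing sheaf is $\calO(k_1)$, and every section of $\calO(k_0)$ on it comes from $\PP^n$. The points of $A$ are smooth on $\overline Y$, because their multipliers differ from $1$. By Serre duality, it suffices to show that $\calO(k_1-k_0)(A)$ has no nonzero section. The curve $Y^*$ is irreducible, and on its closure this line bundle has degree $(k_1-k_0)\nu/d+a<0$. Its degree on every other component is negative too. As $\overline Y$ is reduced, the claim follows.

\smallskip
\textbf{Step 2}. Fix a graded monomial order in which $z_0$ is the least variable. Let $\mathcal S$ be the set of monomials that are not leading monomials of elements of the ideal of $A$. Write them as $z^Iz_0^j$, where $z^I=z_1^{I_1}\cdots z_{n-1}^{I_{n-1}}$. The set $\mathcal S$ is a basis for the functions on $A$, and it is closed under taking divisors. Its elements have degree at most $k_0$ by Step~1, and they satisfy $I_i<d$ by~\eqref{eq:Y}.

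Let $\bar I$ and $\bar\jmath$ be the means of $|I|:=\sum_iI_i$ and of $j$ over $\mathcal S$. When all exponents but one are fixed, the remaining one runs over an initial segment of the nonnegative integers. Hence
\begin{equation}
\label{eq:means}
0\leq\bar I\leq\frac{(n-1)(d-1)}{2}\qquad\text{and}\qquad\bar\jmath\leq\frac{k_0-\bar I}{2}.
\end{equation}
Let $\Delta$ be the determinant of the matrix with rows indexed by $A$ and columns by $\mathcal S$, whose entries are the values of the monomials. Then $\Delta^2$ is a nonzero rational integer.

On $A$, every monomial is a linear combination of elements of $\mathcal S$ that are no larger. So replacing each element of $\mathcal S$ by a polynomial with the same leading term, up to sign, changes $\Delta$ by at most a sign. We make one such replacement at the archimedean place and another at $p$.

\smallskip
\textbf{Step 3}. Write $j=\sum_ij_id^i$ in base $d$. With $c=z_1-z_0^d$, the leading term of $a_i(c)$ is $\pm z_0^{d^i}$. We may thus replace $z^Iz_0^j$ by $z^Iz_0^{j_0}\prod_{i\geq 1}a_i(c)^{j_i}$. Every $z_i$ and every $a_i(c)$ is bounded by $B$ on $A$.

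We use the classical bound $\frac{d-1}{2}\log_d(J+1)$ for the mean digit sum of an integer chosen uniformly in $[0,J]$; see \cite{DG}. To prove it, note that given the other digits, each digit is uniform on some set $\{0,\dots,t-1\}$ with $t\leq d$. Its conditional mean is $\frac{t-1}{2}\leq\frac{d-1}{2}\log_dt$, and the conditional entropies of the digits sum to at most $\log(J+1)$. Hadamard's inequality now gives
\begin{equation}
\label{eq:arch}
\frac2a\log|\Delta|\leq\log a+\frac{2\log 2}{d-1}\,\bar I+(\log_d2)\log(k_0+1).
\end{equation}

\textbf{Step 4}. Embed $\overline\QQ$ in $\overline\QQ_p$. Partition $A$ into classes according to the reduction of $u:=z_1-z_0$ in $\overline{\mathbb F}_p$. We claim that every nonempty class has at least $W$ elements.

Let $(c,z_0)\in A$ and $0\leq i<n$. The value of $u$ at $(c,z_i)\in A$ is $z_{i+1}-z_i$, which is congruent to $u^{d^i}$. The elements of $\mathrm{Gal}(\overline\QQ_p/\QQ_p)$ that induce the inverse of $x\mapsto x^{d^i}$ on $\overline{\mathbb F}_p$ form a coset of the inertia group, and they carry $(c,z_i)$ into the class of $(c,z_0)$. By~\eqref{eq:ram}, the ramification index of $\QQ_p(c)$ is at least $g(M-\kappa)$, so we obtain at least that many points. Different $i$ give different points, because the index $t\in[m,m+n)$ for which $z=a_t(c)$ is a Galois invariant of $(c,z)$. This proves the claim.

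\smallskip
\textbf{Step 5}. Let $\calO_p$ be the ring of integers of a sufficiently large finite extension of $\QQ_p$, containing an element $\varpi$ with $\varpi^{\varphi(d)}=p$. Set $t:=\varpi z_0$ and $y_i:=f^i(z_0)-z_0$. Then $y_1=u$, and
\[ y_{i+1}=y_i^d+u+\sum_{k=1}^{d-1}\binom dk z_0^ky_i^{d-k}. \]
For $0<k<d$, we have $v\big(\binom dk\big)=e-v(k)\geq k/\varphi(d)$. Indeed, if $v(k)=e-1$ then $k\leq\varphi(d)$, and in any case $k<2\varphi(d)$. Therefore $\binom dkz_0^k\in t\calO_p[t]$, and $y_i\in\calO_p[t,u]$.

The curve $Y$ is given by $y_n=0$. The polynomial $y_n$ is monic in $u$, and modulo $t$ and the maximal ideal of $\calO_p$ it is the separable polynomial $u+u^d+\dots+u^{d^{n-1}}$. By Hensel's lemma, it splits into linear factors over $\calO_p[[t]]$, with distinct reductions. Consequently, on each class of $A$, every $y_i$ is given by a single power series in $\calO_p[[t]]$, evaluated at points $t\in\varpi\calO_p$.

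For $1\leq i<n$, the leading term of $y_i=z_i-z_0$ is $z_i$. So we may replace $z^Iz_0^j$ by $y^Iz_0^j=\varpi^{-j}y^It^j$. A $w\times w$ determinant of values of series in $\calO_p[[t]]$ at $w$ points of $\varpi\calO_p$ is divisible by the Vandermonde determinant of those points, and hence by $\varpi^{w(w-1)/2}$. Laplace expansion along the classes, together with Step~4 and~\eqref{eq:means}, yields
\[ \varphi(d)\,v(\Delta)\geq a\Big(\frac{W-1}{2}-\bar\jmath\Big)\geq\frac a2\Big(\frac W2-(n-1)(d-1)+\bar I\Big). \]
Here we have used $k_0\leq(n-1)(d-1)-1+W/2$.

Finally, $\log|\Delta|\geq v(\Delta)\log p$, because $\Delta^2$ is a nonzero integer. Comparing with~\eqref{eq:arch} gives an inequality that is linear in $\bar I$. It must hold at one of the two endpoints in~\eqref{eq:means}, and either one implies~\eqref{eq:det}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:irr}]
By the results cited in the introduction, we may assume that $n\geq 2$, and that $n\geq 4$ if $d=2$. We show that~\eqref{eq:det} fails. Its left side minus its right side increases with $X$ when $nX\log p>4$, so we may replace $X$ by the lower bounds given below.

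\smallskip
\textbf{Case 1}. If $d=2$, then $m,n\geq 4$, so $X\geq 8$. Also $\gamma=\frac32\log 2$. With $X=8$, inequality~\eqref{eq:det} becomes $1.5n+2.5\leq\log_2(20n^2)$, which fails for all $n\geq 4$.

\smallskip
\textbf{Case 2}. If $d=3$, then $X\geq 8$, and~\eqref{eq:det} implies
\[ 4.39n\leq\log(8n)+2.35(n-1)+0.64\log(10n). \]
If $d=4$, then $X\geq 15$, and~\eqref{eq:det} implies
\[ 5.19n\leq\log(15n)+2.6(n-1)+0.5\log(18n). \]
Both inequalities fail for all $n\geq 2$.

\smallskip
\textbf{Case 3}. If $d\geq 5$, then $X\geq 5e$. Indeed, $X=p^r$ when $m=2$, and $X\geq p(d-1/d)\geq 5e$ when $m\geq 3$. We also have $\gamma\leq\log d$ and $e\varphi(d)\leq d^2/5$. With $X=5e$, we get $W/2\leq nd^2/2$ and $W/2+n(d-1)\leq 0.7nd^2$, so~\eqref{eq:det} implies
\[ \frac n2\log 5\leq\log(2n)+(\log_52)\log(0.7n). \]
At $n=2$, the left side exceeds $1.60$ and the right side is less than $1.54$. For $n\geq 2$ the left side has the larger derivative, so the inequality never holds.
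\end{proof}

\begin{remark}
For $d=2$, the right side of~\eqref{eq:det} is asymptotic to $2.5\,n\log 2$ as $n\to\infty$. The left side is $n\log 2$ for $m=2$ and $2n\log 2$ for $m=3$. Thus Proposition~\ref{prop:det} does not reach these two tail lengths.
\end{remark}

\section{Proving Theorem~\ref{thm:main}}
\label{sec:finish}
If $\ell\nmid n$, then $G_{d,m,\ell}^{\zeta}(c_0)$ is a unit by \cite[Proposition~2.1]{BG2}, and if $\ell=n$, then it is zero. So let $\ell$ be a proper divisor of $n$. For every root $\alpha$ of $G_{d,m,\ell}^{\zeta}$, Lemma~3.3, Corollary~4.2 and Remark~4.3 of \cite{BG2} show that $G_{d,m,n}^{\zeta}(\alpha)$ is a unit times $\Phi_{n/\ell}(\lambda(\alpha))$. Hence
\[ \prod_{G_{d,m,n}^{\zeta}(c_0)=0}G_{d,m,\ell}^{\zeta}(c_0)=\pm\prod_{G_{d,m,\ell}^{\zeta}(\alpha)=0}G_{d,m,n}^{\zeta}(\alpha) \]
is a unit times $\Res(P_{d,m,\ell}^{\zeta},\Phi_{n/\ell})$. By Theorem~\ref{thm:res}, it is not a unit, so some factor on the left is not a unit. If $G_{d,m,n}^{\zeta}$ is irreducible over $\QQ(\zeta)$, then those factors are all conjugate, and none of them is a unit. This proves part~(2). Part~(1) follows from part~(2) and Theorem~\ref{thm:irr}. \qed

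\end{document}
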